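# Local monodromy of semisimple local systems at normal crossings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a semisimple complex local system on the complement of a normal crossing divisor in a smooth quasi-projective variety. We do not assume that $V$ is rigid or defined over a number field. At a point of the divisor, the logarithms of the unipotent parts of the local monodromies form a commuting tuple of nilpotent maps. We prove that this tuple is defined over a CM field and is polarized under every embedding of that field. Consequently, near the point and up to rank one twists, $V$ is a direct summand of an integral polarized variation of Hodge structure. Only finitely many tuples occur in each rank on a given variety. We determine exactly which tuples with $N_iN_j=0$ occur. We also show that, up to rank five, the tuples are direct summands of those coming from families of abelian varieties.

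## 1 Introduction

### 1.1 Local monodromy in several variables

Let $X$ be a smooth connected quasi-projective complex variety, and let $D$ be a simple normal crossing divisor. We put $U=X-D$. Let $x$ be a point lying on exactly $k\ge1$ components of $D$. A small neighbourhood of $x$ meets $U$ in $B^*\simeq(\Delta^*)^k\times\Delta^{n-k}$.

Let $V$ be a complex local system on $U$, and let $V_x$ be its fibre at a point of $B^*$. The loops around the $k$ components act on $V_x$ by commuting operators $T_1,\dots,T_k$. Let $N_i$ be the logarithm of the unipotent part of $T_i$. For $\chi\in(\mathbf C^*)^k$, let $V_{x,\chi}$ be the corresponding simultaneous generalized eigenspace.

**Definition 1.1.** A *tuple* over a field is a finite-dimensional vector space $M$ with commuting nilpotent endomorphisms $N_1,\dots,N_k$. It is *graded* if $M=\bigoplus_hM_h$ and $N_iM_h\subset M_{h-2}$. We put $N(a)=\sum a_iN_i$.

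We study the following inverse problem.

> Which tuples are isomorphic to $V_{x,\chi}$ for a semisimple local system $V$?

Without semisimplicity, every tuple occurs on $(\mathbf C^*)^k$. For $k=1$ a tuple is just a Jordan type. For $k\geq2$ tuples have continuous moduli. The first example is $(N,\rho N)$ on $\mathbf C^2$, with $N\ne0$ and $\rho\in\mathbf C$.

The restrictions known for general $V$ are inequalities from Hodge theory.

**Definition 1.2.** A *polarization* of a graded complex tuple $M$ is a Hermitian form $Q$ with the following properties, for all $a\in\mathbf R_{>0}^k$ and $h\ge0$.

- **(P1)** $Q(M_j,M_l)=0$ unless $j+l=0$, and each $N_i$ is self-adjoint.
- **(P2)** $N(a)^h:M_h\to M_{-h}$ is an isomorphism.
- **(P3)** $(-1)^{\lfloor h/2\rfloor}Q(u,N(a)^hu)>0$ for every non-zero $u\in P_h(a):=M_h\cap\operatorname{Ker}N(a)^{h+1}$.

A complex tuple is *polarizable* if it has a grading and a polarization. It is *totally polarizable* if its conjugate $M^\sigma$ is polarizable for every $\sigma\in\operatorname{Aut}(\mathbf C)$.

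Polarizations of monodromy tuples come from the work of Cattani, Kaplan and Schmid [CKS] for variations of Hodge structure, and of Mochizuki [Mo1, Mo2] for semisimple local systems. The classification of polarizable cones is studied in [BrPR, KPR]. These conditions cannot detect arithmetic. For every real $\rho>0$, the period map $z_1+\rho z_2$ gives a real polarized variation on $(\Delta^*)^2$ with tuple $(N,\rho N)$.

Arithmetic restrictions are known under additional global hypotheses. Simpson [Si1] conjectured that rigid local systems are of geometric origin, and in particular are direct summands of integral variations of Hodge structure. Esnault and Groechenig [EG] proved integrality in the cohomologically rigid case. In rank two there is the classification of Corlette and Simpson [CS].

We show that near $x$ the integral Hodge-theoretic conclusion holds for every semisimple local system.

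### 1.2 Main results

#### 1.2.1 Arbitrary rank

**Theorem 1.1.** *Let $V$ be a semisimple local system on $U$.*

1. *Each $V_{x,\chi}$ is totally polarizable. It is isomorphic to $M_K\otimes_K\mathbf C$, where $K\subset\mathbf C$ is a CM field and $M_K$ is a graded tuple over $K$. Moreover, $M_K$ has a Hermitian form which is a polarization under every embedding $K\to\mathbf C$.*
2. *We have $V_{|B^*}\simeq\bigoplus_\chi L_\chi\otimes V_\chi$, where $L_\chi$ has rank one and $V_\chi$ is a direct summand of the complex local system of a polarized $\mathbf Z$-variation of Hodge structure on $B^*$. If the $T_i$ are quasi-unipotent, then $V_{|B^*}$ is itself such a direct summand.*

**Theorem 1.2.** *Fix $X$, $D$, $x$ and $r$. As $V$ runs through all semisimple local systems of rank $r$ on $U$, the tuples $V_x$ and $V_{x,\chi}$ fall into finitely many isomorphism classes.*

For example, take a semisimple representation of the pure braid group on $m$ strands. Consider the full twists on the first $j$ strands, for $2\le j\le m$. The logarithms of their unipotent parts are simultaneously conjugate to matrices over a CM field, with finitely many possibilities in each dimension. To see this, put the first point at $0$ and the $j$-th at $u_ju_{j+1}\cdots u_m$, and apply the theorems at $u=0$.

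**Corollary 1.1.** *Let $W$ be the weight filtration of $N_1+\dots+N_k$ on $V_{x,\chi}$. Up to a non-zero constant, the polynomial*
$$\det\bigl(N(a)^h:\operatorname{Gr}^W_h\to\operatorname{Gr}^W_{-h}\bigr)$$
*has totally real algebraic coefficients. None of its Galois conjugates vanishes on $\mathbf R^k_{>0}$.*

#### 1.2.2 Realization

The inverse problem has a complete answer for tuples with vanishing products.

**Theorem 1.3.** *Let $M$ be a complex tuple with $N_iN_j=0$ for all $i,j$. The following are equivalent.*

1. *$M\simeq V_{x,\chi}$ for some $X,D,x,\chi$ and some semisimple $V$.*
2. *$M$ is totally polarizable.*
3. *$M$ is the sum of a trivial tuple and a tuple $\left(\begin{smallmatrix}0&B_i\\0&0\end{smallmatrix}\right)$. Here the $B_i$ are Hermitian matrices over a CM field, positive semidefinite under every embedding, and $\sum B_i$ is invertible.*
4. *$M\simeq V_x$ for a direct summand $V$ of $R^1f_*\mathbf C$, where $f$ is an abelian scheme over some $U$, with unipotent monodromy at $x$.*

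In particular, $(N,\rho N)$ occurs if and only if $\rho$ is zero or a totally positive algebraic number. The local variations above with $\rho=\sqrt2$ or $\rho=\pi$ are not even direct summands of restrictions of global semisimple local systems.

**Theorem 1.4.** *A complex tuple of dimension at most $5$ is totally polarizable if and only if it is a direct summand of the tuple of $\bigoplus_mR^mf_*\mathbf C$ at $x$, for some abelian scheme $f$ as in Theorem 1.3 (4). In particular, this applies to every $V_{x,\chi}$ when $V$ is semisimple of rank at most $5$.*

#### 1.2.3 Positive characteristic

**Corollary 1.2.** *Let $\mathcal O$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with algebraically closed residue field. Let $\mathcal X/\mathcal O$ be smooth and projective with geometrically connected fibres, and let $\mathcal D$ be a relative simple normal crossing divisor. Let $\mathcal F$ be a semisimple tame lisse $\overline{\mathbf Q}_\ell$-sheaf on the special fibre of $\mathcal X-\mathcal D$, where $\ell\ne p$. Then Theorem 1.1 (1) holds for its local monodromy tuples, under any isomorphism $\overline{\mathbf Q}_\ell\simeq\mathbf C$.*

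### 1.3 Polarization and Galois conjugation

The analytic input is Mochizuki's limiting mixed twistor theorem. It was proved in the nilpotent case in [Mo1], and in general, with the polarization, in [Mo2]. Together with a functorial splitting of mixed twistor structures, it shows that $V_{x,\chi}$ is polarizable.

A polarization identifies the complex conjugate of a tuple with its transpose. Transposition commutes with every automorphism of $\mathbf C$, and these automorphisms preserve semisimplicity. Hence complex conjugation commutes with all of $\operatorname{Aut}(\mathbf C)$ on the orbit of our isomorphism class. This forces its field of definition to lie in a CM field.

Applying Hodge theory to all Galois conjugates is an old device. Simpson used it for rigid local systems [Si1]; see also Lasell [La] on restrictions to singular subvarieties. Here it is applied to the local tuple, and no rigidity of $V$ is needed.

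### 1.4 Outline of the paper

Section 2 contains lemmas on polarizations and mixed twistor structures. Section 3 describes the totally polarizable tuples. Section 4 proves Theorems 1.1 and 1.2 and the corollaries. Section 5 proves Theorems 1.3 and 1.4.

### 1.5 Some remarks

Theorems 1.1 and 1.2 hold in every rank and dimension. The converse part of the inverse problem is solved only in the cases of Section 5. We do not know whether every totally polarizable tuple is a direct summand of some $V_{x,\chi}$, and the first undecided dimension is six. We also do not know whether Corollary 1.2 holds for pure sheaves on pairs that do not lift to characteristic zero.

### 1.6 Notation

We put $\mathbf 1=(1,\dots,1)$, and $c$ denotes complex conjugation. The field of all totally real algebraic numbers is $\mathbf Q^{\rm tr}$, and $\mathbf Q^{\rm cm}=\mathbf Q^{\rm tr}(\sqrt{-1})$. Hermitian forms are linear in the first variable. On a tensor product of tuples, the operators are $N_i\otimes1+1\otimes N_i$.

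## 2 Preliminary for tuples and twistor structures

### 2.1 Polarizations

We use two elementary facts without further comment.

First, multiplying all $N_i$ by the same non-zero constant does not change the isomorphism class of a graded tuple. Indeed, one can rescale the spaces $M_h$.

Second, under (P2) the weight filtration of $N(a)$ is $W_h=\bigoplus_{j\le h}M_j$. Hence a polarizable tuple is isomorphic to its associated graded tuple for the weight filtration of $N(\mathbf 1)$, and the latter has a polarization for its natural grading.

Given $Q$, define
$$s(u,v)=(-1)^{\lfloor h/2\rfloor}Q(u,v)\qquad(u\in M_h).\tag{2.1}$$
Then (P1) and (P3) say that the $N_i$ are skew for $s$, and that $s(u,N(a)^hu)>0$ on $P_h(a)-\{0\}$. The form $s$ is Hermitian on the even part and skew-Hermitian on the odd part. Thus Definition 1.2 describes a sum of two split polarized mixed Hodge structures of Tate type.

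**Lemma 2.1.** *Let $M$ be a graded complex tuple satisfying (P2). A polarization is non-degenerate. Polarizations form an open subset of the real vector space of Hermitian forms satisfying (P1).*

**Proof.** Let $Q$ satisfy (P1). For $h\ge0$, the decomposition
$$M_h=P_h(a)\oplus N(a)M_{h+2}$$
is orthogonal for $Q(\cdot,N(a)^h\cdot)$. Suppose that (P3) holds for $a=\mathbf 1$. Descending induction on $h$ shows that $Q$ is non-degenerate.

It follows that $Q(\cdot,N(a)^h\cdot)$ is non-degenerate on $P_h(a)$ for every $a\in\mathbf R^k_{>0}$. These subspaces vary continuously, so the signature is constant. Therefore (P3) for all $a$ is equivalent to (P3) for $a=\mathbf 1$, which is an open condition. ∎

**Lemma 2.2.** *Direct sums and direct summands of polarizable tuples are polarizable. The same holds for totally polarizable tuples.*

**Proof.** Only direct summands need an argument. Let $M$ be graded and polarized, and let $E$ be its endomorphism algebra as an ungraded tuple. Since the $N_i$ are homogeneous, $E$ is graded. Its elements preserve the weight filtration of $N(\mathbf 1)$. Hence $E=E_0\oplus E_{<0}$, and $E_{<0}$ is a nilpotent ideal.

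Let $e\in E$ be an idempotent, with degree zero part $e_0$. The element
$$g=e_0e+(1-e_0)(1-e)\in1+E_{<0}$$
is invertible and satisfies $ge=e_0g$. Thus $eM\simeq e_0M$. The latter is a graded direct summand, so it inherits (P1)–(P3).

For the last statement, apply this to each $M^\sigma$. ∎

### 2.2 Splitting of mixed twistor structures

A mixed twistor structure [Si2] is a vector bundle $S$ on $\mathbb P^1$ with a finite increasing filtration $W$ by subbundles, such that $\operatorname{Gr}^W_hS$ is a direct sum of copies of $\mathcal O(h)$. The next lemma is a twistor analogue of Deligne's splitting of a mixed Hodge structure.

**Lemma 2.3.** *Let $f_1,\dots,f_k:S\to S(2\infty)$ satisfy $f_i(W_j)\subset W_{j-2}(2\infty)$ for all $j$. Put*
$$M_h=H^0\bigl(\mathbb P^1,\operatorname{Gr}^W_hS(-h\infty)\bigr),$$
*with the induced maps $f_i:M_h\to M_{h-2}$. For every $\lambda\in\mathbf C$ there is an isomorphism $\bigoplus_hM_h\to S_{|\lambda}$ commuting with all the $f_i$.*

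**Proof.** Put $m(h,h)=-h$, and $m(h,j)=-j-1$ for $j<h$. Inside the sheaf of sections of $S$ with arbitrary poles at $\infty$, define
$$S^{[h]}=\sum_{j\le h}W_j\bigl(m(h,j)\,\infty\bigr).$$
The number $m(h,j)$ is non-increasing in $j$. Splitting $W$ locally near $\infty$, we see that the graded pieces of $S^{[h]}$ are $\operatorname{Gr}_j^WS(m(h,j)\infty)$.

For $j<h$ these pieces are sums of copies of $\mathcal O(-1)$, so they have no cohomology. Therefore $H^0(S^{[h]})\to M_h$ is an isomorphism.

Evaluation at $\lambda$ now gives a map $M_h\to W_{h|\lambda}$ lifting the isomorphism $M_h\to\operatorname{Gr}^W_hS_{|\lambda}$. The sum of these maps is an isomorphism. Finally, $m(h-2,j-2)=m(h,j)+2$, so $f_i$ maps $S^{[h]}$ into $S^{[h-2]}$. This gives the compatibility. ∎

## 3 Totally polarizable tuples

### 3.1 The field of definition

**Proposition 3.1.** *A totally polarizable tuple is defined over a CM field.*

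**Proof.** Write $M$ as a point of $M_r(\mathbf C)^k$, and let $O$ be its orbit under simultaneous conjugation. Let $O^t$ be the orbit of the transposed tuple.

If $Q(u,v)={}^tu\,G\,\bar v$ is a polarization, then $G$ is invertible and ${}^tN_i\,G=G\,\overline{N_i}$. Thus $cO=O^t$. The same argument for $M^\sigma$ gives $c\sigma O=\sigma(O^t)$. Hence
$$\sigma^{-1}c\,\sigma\,O=cO\qquad\text{for all }\sigma\in\operatorname{Aut}(\mathbf C).\tag{3.1}$$

Let $K_0$ be the smallest field of definition of the Zariski closure of $O$. An automorphism of $\mathbf C$ preserves this closure exactly when it fixes $K_0$ pointwise. So (3.1) gives
$$\overline{\sigma(\alpha)}=\sigma(\bar\alpha)\qquad(\alpha\in K_0,\ \sigma\in\operatorname{Aut}(\mathbf C)).$$
It follows that every conjugate of $\operatorname{Re}\alpha$ and of $\operatorname{Im}\alpha$ is real. A transcendental number has a non-real conjugate, so both numbers lie in $\mathbf Q^{\rm tr}$. We conclude that $K_0\subset\mathbf Q^{\rm cm}$.

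The orbit $O$ is the locus in its closure where the stabilizer has minimal dimension. Hence it is a homogeneous space of $GL_r$ defined over $\mathbf Q^{\rm cm}$.

The field $\mathbf Q^{\rm cm}$ is algebraic over $\mathbf Q$ and contains all roots of unity. Therefore it has cohomological dimension at most one [Se, II.3.3]. By Springer's theorem, over a perfect field of dimension at most one, every homogeneous space of a connected linear algebraic group has a rational point [Se, III.2.4].

So $O$ has a point over $\mathbf Q^{\rm cm}$. Its coordinates lie in $F(\sqrt{-1})$ for some totally real number field $F$. ∎

### 3.2 Rational polarizations

**Theorem 3.1.** *For a complex tuple $M$, the following are equivalent.*

1. *$M$ is totally polarizable.*
2. *$M\simeq M_K\otimes_K\mathbf C$, where $M_K$ is a graded tuple over a CM field $K$, with a Hermitian form that is a polarization under every embedding of $K$.*
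3. *$M$ is a direct summand of $M_{\mathbf Q}\otimes\mathbf C$, where $M_{\mathbf Q}$ is a graded tuple over $\mathbf Q$, with a rational symmetric form whose Hermitian extension is a polarization.*

**Proof.** Assume (1). By Proposition 3.1, $M$ has a model $M_K$ over a CM field $K$. Replace it by its associated graded tuple for the weight filtration of $N(\mathbf 1)$. This does not change the isomorphism class of $M$. Every embedding $\tau:K\to\mathbf C$ extends to an automorphism of $\mathbf C$, so the graded tuple $M_\tau=M_K\otimes_\tau\mathbf C$ has a polarization.

Let $F$ be the real subfield of $K$. Let $\mathcal H$ be the $F$-vector space of Hermitian forms on $M_K$ satisfying (P1). Choose one $\tau$ above each real place of $F$. Then
$$\mathcal H\otimes_{\mathbf Q}\mathbf R=\prod_\tau\mathcal H_\tau,$$
where $\mathcal H_\tau$ is the corresponding space of Hermitian forms on $M_\tau$.

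By Lemma 2.1, the polarizations form a non-empty open subset of each factor. Since $\mathcal H$ is dense in the product, some $Q\in\mathcal H$ is a polarization at every chosen $\tau$. It is then also a polarization at every $\bar\tau$. This proves (2).

Assume (2). Regard $M_K$ as a tuple over $\mathbf Q$, with the form $\operatorname{Tr}_{K/\mathbf Q}Q$. Its complexification is the orthogonal sum of the polarized tuples $M_\tau$ over all embeddings $\tau$. This proves (3).

Assume (3). The tuple $M_{\mathbf Q}\otimes\mathbf C$ is polarizable and is isomorphic to all its conjugates. Lemma 2.2 gives (1). ∎

**Corollary 3.1.** *Let $M$ be totally polarizable. The local system on $(\Delta^*)^k$ with monodromies $\exp N_i$ is a direct summand of the complexification of a polarized $\mathbf Z$-variation of Hodge structure.*

**Proof.** Take $M_{\mathbf Q}$ as in Theorem 3.1 (3). After multiplying the $N_i$ by a common positive integer, the maps $\exp N_i$ preserve a lattice in its even part and in its odd part.

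For $w\in\{0,1\}$, put
$$F^p=\bigoplus_{h\ge2p-w,\ h\equiv w\ (2)}M_{\mathbf Q,h}\otimes\mathbf C .$$
With the form (2.1), this makes the part of parity $w$ an $\mathbf R$-split mixed Hodge structure, polarized by every $N(a)$ with $a\in\mathbf R_{>0}^k$.

For such a structure, $\exp(\sqrt{-1}N(a))F$ is a polarized Hodge structure of weight $w$ [CKS, Lemma 3.12]. Since $N_iF^p\subset F^{p-1}$, the filtrations $\exp(\sum z_iN_i)F$, for $\operatorname{Im}z_i>0$, define a polarized $\mathbf Z$-variation on $(\Delta^*)^k$.

To obtain a single weight, tensor the odd part with the first homology of a fixed elliptic curve. ∎

## 4 Local monodromy of semisimple local systems

### 4.1 The limiting mixed twistor structure

We recall the notion of a polarized mixed twistor structure of weight zero in $k$ variables [Mo2, §3]. It consists of:

- a mixed twistor structure $(S,W)$;
- commuting morphisms $\mathcal N_i:S\to S\otimes\mathbb T(-1)$, where $\mathbb T(-1)\simeq\mathcal O(2)$ is pure of weight two;
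- a symmetric pairing $\mathcal S$ between $S$ and its antipodal conjugate, for which the $\mathcal N_i$ are skew.

For every $a\in\mathbf R_{>0}^k$, the filtration $W$ is required to be the weight filtration of $\mathcal N(a)$, and $\mathcal S(\mathcal N(a)^h\cdot,\cdot)$ is required to polarize the primitive part of $\operatorname{Gr}^W_hS$.

**Theorem 4.1 (Mochizuki).** *Let $V$ be semisimple. For each $\chi$ there is such a structure whose fibre at $\lambda=1$ is isomorphic to $(V_{x,\chi},\kappa N_1,\dots,\kappa N_k)$, for a constant $\kappa\ne0$.*

We explain how this statement is read from the references. Compactify $U$ by a normal crossing divisor without changing $X$ near $x$. By [Mo3, Theorem 1.1], $V$ has a tame pure imaginary pluri-harmonic metric.

To each multi-index $u$ of its KMS spectrum at $x$, [Mo2, §11.3] attaches a bundle $S^{\rm can}_u$. It is a polarized mixed twistor structure by [Mo2, §12.2, Theorem 12.22]. Its fibre at $\lambda=1$ is a graded piece of a generalized eigenspace of the monodromy, for the filtration by order of growth of flat sections.

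For a KMS value $(b,\alpha)$, this order is $2\operatorname{Re}\alpha$, and the eigenvalue is $\exp(-2\pi\sqrt{-1}(\alpha-b-\bar\alpha))$. In the pure imaginary case the order is zero, and the eigenvalue determines $(b,\alpha)$ up to adding an integer to $b$. So the fibre is the whole space $V_{x,\chi}$.

**Proposition 4.1.** *If $V$ is semisimple, then $V_{x,\chi}$ is polarizable.*

**Proof.** Take $S$ from Theorem 4.1. By Lemma 2.3 and rescaling, $V_{x,\chi}$ is isomorphic to the graded tuple $M=\bigoplus M_h$ attached to $\operatorname{Gr}^WS$. Property (P2) holds because $W$ is the weight filtration of every $\mathcal N(a)$.

The graded object is a polarized mixed twistor structure of split type. Such a structure comes from a split polarized complex mixed Hodge structure [Mo2, §3.7]. Explicitly, write
$$\operatorname{Gr}^W_hS=M_h\otimes\mathcal O(p,q),\qquad(p,q)=(\lceil h/2\rceil,\lfloor h/2\rfloor),$$
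where $\mathcal O(p,q)\simeq\mathcal O(p+q)$ is the rank one twistor structure of Hodge type $(p,q)$.

The pairing becomes a sesquilinear form $s$ pairing $M_h$ with $M_{-h}$, for which the $N_i$ are skew. The number $p-q$ depends only on the parity of $h$. Hence, after multiplying $s$ by a constant on each parity, it is $(-1)^h$-Hermitian and satisfies $s(u,N(a)^hu)>0$ on $P_h(a)-\{0\}$. Formula (2.1) gives a polarization $Q$. ∎

### 4.2 Proof of Theorem 1.1

Let $\sigma\in\operatorname{Aut}(\mathbf C)$. Applying $\sigma$ to the monodromy matrices of $V$ gives a semisimple local system $V^\sigma$ on the same variety $U$.

The Jordan decomposition and the logarithm of a unipotent matrix commute with $\sigma$. Thus
$$(V_{x,\chi})^\sigma\simeq(V^\sigma)_{x,\sigma(\chi)}.$$
By Proposition 4.1, $V_{x,\chi}$ is totally polarizable. Theorem 3.1 gives (1).

Let $L_\chi$ be the rank one local system on $B^*$ with monodromy $\chi$. Let $V_\chi$ be the local system with fibre $V_{x,\chi}$ and monodromies $\exp N_i$. Then $V_{|B^*}=\bigoplus L_\chi\otimes V_\chi$, and Corollary 3.1 applies to each $V_\chi$.

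If $\chi$ has finite order, then $L_\chi$ is a direct summand of an integral local system with finite monodromy. The latter is a polarized variation of type $(0,0)$. This proves (2). ∎

### 4.3 Proof of Theorem 1.2

The group $\pi_1(U)$ is finitely generated, so $R=\operatorname{Hom}(\pi_1(U),GL_r(\mathbf C))$ is an affine algebraic set. Irreducibility is an open condition. Taking direct sums and conjugating, we see that the semisimple representations form a constructible subset $R^{\rm ss}$.

The matrix $N_i$ is characterized by three conditions: it is nilpotent, it commutes with $T_i$, and $T_i\exp(-N_i)$ is diagonalizable. These conditions are constructible. By Chevalley's theorem, the set $I\subset M_r(\mathbf C)^k$ of tuples arising from $R^{\rm ss}$ is constructible.

By Theorem 1.1, every $GL_r$-orbit in $I$ has a point over $\overline{\mathbf Q}$. So $I$ is a union of countably many orbits.

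Let $Y\subset I$ be irreducible and locally closed. By Baire's theorem, one of these orbits meets $Y$ in a Zariski dense subset, and therefore contains a dense open subset of $Y$. Induction on the dimension shows that finitely many orbits cover $I$.

Each $V_{x,\chi}$ is a direct summand of $V_x$. By the Krull–Schmidt theorem, these summands also fall into finitely many classes. ∎

### 4.4 Proofs of the corollaries

**Proof of Corollary 1.1.** Use the model $M_K$ of Theorem 1.1, and choose $Q$-dual bases of $M_h$ and $M_{-h}$. For real $a$, the matrix of $N(a)^h$ is Hermitian. Hence its determinant has coefficients in the real subfield of $K$. The non-vanishing is (P2) under each embedding. ∎

**Proof of Corollary 1.2.** The specialization map from the fundamental group of the geometric generic fibre of $\mathcal X-\mathcal D$ to the tame fundamental group of the special fibre is surjective [SGA1, Exposé XIII]. A point of a stratum of the special fibre lifts to the corresponding smooth stratum over $\mathcal O$. Specialization identifies the prime-to-$p$ inertia groups at the two points, compatibly with their factors.

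Descend the generic pair and the lifted point to a countable field, and embed that field in $\mathbf C$. The topological fundamental group is dense in the étale fundamental group. So $\mathcal F$ gives a semisimple complex local system with the same local tuple, for a suitable generator of the prime-to-$p$ roots of unity. Theorem 1.1 applies.

A change of generator multiplies all $N_i$ by the same $\ell$-adic unit, and so does not change the isomorphism class. ∎

## 5 Realization by abelian schemes

### 5.1 Algebraization

We use the following parametrized approximation theorem, a consequence of Popescu's desingularization [BiPR, Theorem 1.2].

> Let $y(z)$ be a convergent power series solution of a polynomial system $\Phi(z,y)=0$ over $\mathbf C$. Then there are an algebraic power series solution $y(z,t)$, in additional variables $t$, and convergent series $t(z)$ with $t(0)=0$, such that $y(z)=y(z,t(z))$.

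**Lemma 5.1.** *Let $\overline Z$ be a projective variety and $Z\subset\overline Z$ a Zariski open subset. Let $\varphi:\Delta^k\to\overline Z$ be holomorphic, with $\varphi((\Delta^*)^k)\subset Z$. There are a connected affine étale neighbourhood $(X,x)$ of $0\in\mathbb A^k$ and a morphism*
$$\psi:X-\{z_1\cdots z_k=0\}\to Z$$
*such that $\psi$ and $\varphi$ are homotopic, as maps to $Z$, on a small punctured polydisc.*

**Proof.** Choose an affine neighbourhood of $\varphi(0)$. In it, let $g_1,\dots,g_l$ generate the ideal of $\overline Z-Z$. By the analytic Nullstellensatz, there are convergent series $v_j$ and an integer $e$ such that
$$\sum_jv_j\,g_j(\varphi)=(z_1\cdots z_k)^e.\tag{5.1}$$

Apply the approximation theorem to $(\varphi,v)$, for the system consisting of (5.1) and the equations of the affine neighbourhood. Denote the first group of components of the resulting solution by $\varphi(z,t)$.

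By (5.1), the maps $\varphi(z,\varepsilon t(z))$, for $0\le\varepsilon\le1$, send a small punctured polydisc into $Z$. At $\varepsilon=0$ all components of the solution are algebraic, hence regular on an étale neighbourhood of the origin. Equation (5.1) holds on that neighbourhood, so $\psi=\varphi(z,0)$ has the required properties. ∎

### 5.2 Proof of Theorem 1.3

The implication (1)⇒(2) is Theorem 1.1. The implication (4)⇒(1) is Deligne's semisimplicity theorem [De].

**(2)⇒(3).** Take $M_K$ and $Q$ from Theorem 3.1. Since $N(a)^2=0$, only the degrees $-1,0,1$ occur, and $M_0$ is a trivial summand. In $Q$-dual bases of $M_1$ and $M_{-1}$, the map $N_i$ is a Hermitian matrix $B_i$ over $K$.

By (P3), $\sum a_iB_i$ is positive definite for all $a\in\mathbf R^k_{>0}$, under every embedding. Letting $a$ tend to a coordinate vector shows that each $B_i$ is positive semidefinite.

**(3)⇒(4).** A trivial summand is obtained from a constant abelian scheme, so we discard it. Let the $B_i$ be $g\times g$ matrices over the CM field $K$. After a common rescaling, their entries lie in $3\mathcal O_K$.

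Let $\Gamma$ be the principal congruence subgroup of level $3$ in the unitary group of the skew-Hermitian form $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on $\mathcal O_K^{2g}$. It is torsion-free. Choose one embedding $\tau$ above each real place of the real subfield. Then $\Gamma$ acts on
$$\mathfrak D=\prod_\tau\Bigl\{\Omega\in M_g(\mathbf C)\ \Big|\ \tfrac1{2\sqrt{-1}}(\Omega-\Omega^*)>0\Bigr\}.$$

The quotient $Z=\Gamma\backslash\mathfrak D$ is a smooth quasi-projective variety [BB]. It carries a polarized abelian scheme whose first homology is the local system $\mathcal O_K^{2g}$ [Sh]. Hence the standard local system $K^{2g}\otimes_K\mathbf C$ is a direct summand of its first cohomology.

For $\operatorname{Im}\zeta_i>0$, the point $\bigl(\sum_i\zeta_i\,\tau(B_i)\bigr)_\tau$ lies in $\mathfrak D$. With $z_i=\exp(2\pi\sqrt{-1}\zeta_i)$, this defines a holomorphic map $\varphi:(\Delta^*)^k\to Z$. Its monodromies are
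$$\begin{pmatrix}1&B_i\\0&1\end{pmatrix}.$$

By Borel's extension theorem [Bo], $\varphi$ extends to a holomorphic map from $\Delta^k$ to the Baily–Borel compactification. Let $\psi$ be given by Lemma 5.1. Homotopic maps pull back a local system to isomorphic local systems. So the pull back of the abelian scheme by $\psi$ satisfies (4). ∎

### 5.3 Proof of Theorem 1.4

The "if" part follows from Deligne's semisimplicity theorem, Theorem 1.1 and Lemma 2.2.

Call a tuple *geometric* if it is a direct summand of the tuple of $\bigoplus R^mf_*\mathbf C$, where $f$ is an abelian scheme with unipotent local monodromy over the complement of $\{z_1\cdots z_k=0\}$ in an étale neighbourhood of $0\in\mathbb A^k$.

Two étale neighbourhoods have a common refinement. By the Künneth formula, geometric tuples are therefore closed under tensor products and direct sums. (For sums, multiply also by a constant elliptic curve.) They are closed under direct summands by definition. By Section 5.2, every totally polarizable tuple with $N_iN_j=0$ is geometric.

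Let $M$ be totally polarizable of dimension at most $5$. By Lemma 2.2, we may assume that $M$ is indecomposable. Take a model $M_K$ with a form $Q$ as in Theorem 3.1, and let $F$ be the real subfield of $K$.

Only one parity of degrees occurs. Let $w$ be the largest degree. If $w\le1$, then $N_iN_j=0$ and we are done. Otherwise (P2) leaves two cases: all non-zero $M_h$ have dimension one, or $w=2$ and $\dim M_2=1$.

**Case 1: all non-zero $M_h$ have dimension one.** The map $N=N(\mathbf 1)$ has a single Jordan block. Each $N_i$ commutes with $N$ and has degree $-2$, so $N_i=\rho_iN$. Self-adjointness gives $\rho_i\in F$.

Under every embedding, $\sum a_i\rho_i$ has no zero on $\mathbf R^k_{>0}$ and equals $1$ at $a=\mathbf 1$. Hence the $\rho_i$ are totally non-negative. The tuple $M$ is the $w$-th symmetric power of the two-dimensional tuple with $B_i=\rho_i$. Thus it is geometric.

**Case 2: $w=2$ and $\dim M_2=1$.** We use the Clifford algebra construction of Kuga and Satake [KS]. The argument works for any $m=\dim M_0$.

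Choose generators $u\in M_2$ and $u'\in M_{-2}$ with $Q(u,u')=-1$. Put $y_i=N_iu$ and $y(a)=\sum a_iy_i$. The matrix
$$-Q(y_i,y_j)=-Q(u,N_iN_ju)$$
is both Hermitian and symmetric, so its entries lie in $F$. By (P3), under every embedding, $-Q$ has signature $(1,m-1)$ on $M_0$ and is positive on $y(a)$ for $a\in\mathbf R^k_{>0}$.

The span of the $y_i$ is therefore non-degenerate. Its orthogonal complement in $M_0$ is a trivial direct summand of $M$, and so it is zero. Hence the $F$-span $L$ of the $y_i$ is an $F$-structure on $M_0$. With $b=-Q_{|L}$, the tuple is given by
$$N_iu=y_i,\qquad N_iv=b(y_i,v)\,u'\quad(v\in L),\qquad N_iu'=0.$$

Rescale $u'$ and $b$ so that $b(y(\mathbf 1),y(\mathbf 1))=1$. Adjoining square roots of totally positive numbers keeps $F$ totally real. So we may choose coordinates on $L$ such that
$$b=\xi_0^2-\xi_1^2-\dots-\xi_{m-1}^2,\qquad y(\mathbf 1)=(1,0,\dots,0).$$
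By connectedness, $y(a)$ lies in the cone $\xi_0>(\xi_1^2+\dots+\xi_{m-1}^2)^{1/2}$ under every embedding.

Choose anticommuting symmetric integer $g\times g$ matrices $\gamma_1,\dots,\gamma_{m-1}$ with $\gamma_j^2=1$. For $v\in L$, put
$$B^\pm(v)=\xi_0(v)\pm\sum_j\xi_j(v)\gamma_j .$$
Then
$$B^+(v)B^-(v')+B^+(v')B^-(v)=2b(v,v').\tag{5.2}$$

The matrices $B^\pm(y(a))$ are positive definite under every embedding. Therefore the tuples $E^\pm$ given by $\left(\begin{smallmatrix}0&B^\pm(y_i)\\0&0\end{smallmatrix}\right)$ are geometric. They are self-dual because the matrices $B^\pm(y_i)$ are symmetric. Hence $\operatorname{Hom}(E^-,E^+)$ is geometric.

Define $\Theta^\pm:M\to\operatorname{Hom}(E^\mp,E^\pm)$ by
$$\Theta^\pm(u)=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
\Theta^\pm(v)=\begin{pmatrix}B^\pm(v)&0\\0&-B^\mp(v)\end{pmatrix},\qquad
\Theta^\pm(u')=\begin{pmatrix}0&-2\\0&0\end{pmatrix}.$$
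By (5.2), and the same identity with the signs exchanged, these maps commute with the $N_i$.

The trace pairing between $\operatorname{Hom}(E^-,E^+)$ and $\operatorname{Hom}(E^+,E^-)$ is invariant. We have
$$\operatorname{tr}\bigl(\Theta^+(u)\Theta^-(u')\bigr)=\operatorname{tr}\bigl(\Theta^+(u')\Theta^-(u)\bigr)=-2g,\qquad
\operatorname{tr}\bigl(\Theta^+(v)\Theta^-(v')\bigr)=2g\,b(v,v'),$$
and the other pairings vanish by degree. So the induced pairing on $M$ is non-degenerate.

It follows that $\Theta^+$ is injective, and that the annihilator of $\Theta^-(M)$ is a complementary subtuple to its image. Thus $M$ is geometric. ∎
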